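# The Arithmetic Fundamental Lemma at singular orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the arithmetic fundamental lemma from the regular semisimple orbits to all semisimple orbits, in every rank and over every $p$-adic field with $p$ odd. At a singular orbit the two cycles may meet in the generic fiber, in any dimension. We define their intersection number by excess intersection theory modulo the stabilizer, and prove that it is the derivative of a finite sum of regularized orbital integrals. The proof is an induction on the stabilizer, in which one passes to the limit $p$-adically.

## 1. Introduction

The arithmetic Gan–Gross–Prasad conjecture predicts a Gross–Zagier formula [GZ] for unitary Shimura varieties of any dimension. In the approach of W. Zhang [Z12], the height of the diagonal cycle is expanded as a sum over orbits and compared with the derivative of a relative trace formula. At a good inert place, the comparison of the regular semisimple terms is the arithmetic fundamental lemma (AFL),
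$$\partial\mathrm{Orb}(g,u)=-\mathrm{Int}(g,u)\cdot\log q. \tag{1.1}$$
Here $\mathrm{Int}(g,u)$ is the intersection number, on a Rapoport–Zink space $\mathcal N$, of the fixed locus $\mathcal N^g$ with a Kudla–Rapoport divisor $\mathcal Z(u)$.

Zhang [Z21] proved (1.1) for strongly regular semisimple elements over $\mathbb Q_p$, with $p\ge n$ odd. Mihatsch [M2] extended it to regular semisimple elements, Mihatsch and Zhang [MZ] to general base fields with $q\ge n$, and Z. Zhang [ZZ] to all $p$-adic fields with $p$ odd. The global expansion, however, has a term for every semisimple orbit, including the self-intersection of the diagonal.

In this paper we formulate and prove (1.1) for **all semisimple orbits**, with no condition on the stabilizer, the rank or the base field other than $p\neq2$ (Theorem 3.5). The statement contains both the group version and the semi-Lie algebra version.

There are two obstacles to defining the right hand side. First, $Y=\mathcal N^g\cap\mathcal Z(u)$ need not be proper, even modulo the stabilizer, because its special fiber can contain formal pieces of non-basic Newton strata. We therefore admit only those cycles and rational equivalences which are invariant under the stabilizer. Chern classes still exist, since Frobenius supplies invariant sections, and zero-cycles now have a degree.

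Second, the horizontal components of $Y$ are models of a smaller Rapoport–Zink tower, and they carry an excess bundle. They contribute local heights. The variation of a height with the model is the degree of an explicit zero-cycle. This leaves one additive constant for each tower, which we fix by a geometric condition.

For the proof we replace $u$ by $u+\varpi^kv$, which makes the stabilizer smaller, and let $k\to\infty$. Both sides then usually grow exponentially. After removal of a term linear in $k$, however, they converge in $\mathbb Q_p$. For example, when $n=2$ a special divisor meets the special fiber with length $1+q+\dots+q^r$. This tends to $-1/(q-1)$, which is the degree of the dual Hodge bundle computed with the Hasse invariant. The main work is to identify the limit in general (§5). The induction starts from the known regular semisimple case. The result is local, and we do not treat the global singular terms.

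Several earlier works are related to ours.

- Singular terms of the Jacquet–Rallis trace formula, without derivatives, were compared by Chaudouard and Zydor [CZ].
- The regularization of regular orbital integrals by Tate integrals is due to W. Zhang [Z14] and W. Lu [Lu].
- Improper intersections of divisors with curves are treated in [GZ] and [BHY].
- R. Chen [C] obtained the corank one arithmetic Siegel–Weil formula as a limit of nonsingular formulas, and we take from him the idea of a limit. His excess locus is a curve, whereas ours has arbitrary dimension.
- Global terms with $u=0$ appear in a remark in [Z21, §14], and in a program on Faltings heights announced by Chen, Lu and Zhang.
- Lemma A.2 is in the spirit of Sen [S], and invariant cycles are used in [FMSS].

### 1.1. Notation

Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, $p$ odd. Let $\varpi$ be a uniformizer of $F_0$, with $\mathrm{val}(\varpi)=1$, and let $q$ be the residue cardinality of $F_0$. Let $\bar k$ be the residue field of $\breve F$.

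As in [Z21, §3], $\mathcal N=\mathcal N_n$ is the unitary Rapoport–Zink space of signature $(n-1,1)$ over $O_{\breve F}$, and $\mathbb V=\mathbb V_n$ is the non-split hermitian space of special homomorphisms. The divisor $\mathcal Z(w)$ is the locus where $w\in\mathbb V$ lifts, and $w^*=\langle\,\cdot\,,w\rangle$.

Cycles have rational coefficients, and are *vertical* if supported on $\varpi=0$. We write $a_k\approx b_k$ if $a_k-b_k\to0$ in $\mathbb Q_p$ as $k\to\infty$.

# Part 1. Formulation

## 2. Semisimple orbits and orbital integrals

### 2.1. Blocks

A *block* is a pair $\beta=(E,\mathbb W)$. Here $E=E_0\otimes_{F_0}F$ for a finite field extension $E_0/F_0$, and $\mathbb W$ is an $E/E_0$-hermitian space of rank $m\ge1$, with form $(\ ,\ )$. We view $\mathbb W$ as hermitian over $F$ through $\mathrm{tr}_{E/F}$.

Let $e,f$ be the ramification index and residue degree of $E_0/F_0$, let $\pi$ be a uniformizer of $E_0$, and put $Q=q^f$. The block is *inert* if $f$ is odd and *split* otherwise.

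Fix a basis of $\mathbb W$ with Gram matrix $\mathrm{diag}(1,\dots,1,\pi^\epsilon)$, where $\epsilon\in\{0,1\}$, and $\epsilon=0$ in the split case. Let $v$ be the first basis vector. If $m\ge2$, put $\beta'=(E,v^\perp)$.

On $H_\beta=\mathrm U(\mathbb W)$ we use the signed Haar measure giving the stabilizer of the lattice spanned by this basis the volume
$$\prod_{a=1}^{m-1}(1-Q^a)\quad\text{(split)},\qquad \Bigl(\frac{1+Q}{1-(-Q)^m}\Bigr)^{\epsilon}\ \prod_{a=1}^{m-1}\bigl(1+(-Q)^a\bigr)\quad\text{(inert)}. \tag{2.1}$$

### 2.2. Semisimple orbits

Let $x=(g,u)\in\mathrm U(\mathbb V)\times\mathbb V$ with $u\ne0$. It is *semisimple* if $\mathbb V_0=F[g]u$ is non-degenerate and $g$ is semisimple on $\mathbb V_0^\perp$; these are the closed orbits. It is regular semisimple if $\mathbb V_0=\mathbb V$.

For semisimple $x$ there is an orthogonal decomposition
$$\mathbb V=\mathbb V_0\oplus\bigoplus_{i\in\Sigma}\mathbb W_i$$
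with blocks $\beta_i=(E_i,\mathbb W_i)$. On $\mathbb W_i$ the element $g$ acts by a generator $\lambda_i$ of $E_i$ over $F$, and the minimal polynomials $P_i$ of the $\lambda_i$ are pairwise coprime. The stabilizer of $x$ is $H_x=\prod H_{\beta_i}$. Let $\Sigma^{\rm in}$ be the set of inert indices.

Let $P_0$ be the characteristic polynomial of $g_0=g|_{\mathbb V_0}$. Put
$$D=\prod_iP_i^{m_i},\qquad P=P_0D,\qquad D^{[i]}=\frac{D}{(T-\lambda_i)^{m_i}}\Big|_{T=\lambda_i},\qquad P^{[i]}=P_0(\lambda_i)D^{[i]}.$$
We call $x$ *strongly semisimple* if $P_0$ is separable and prime to $D$.

We assume from now on that $P$ and all $\langle g^au,u\rangle$ are integral. Otherwise the intersection and all sets of lattices below are empty, and both sides of (1.1) are zero.

### 2.3. Orbit matching

Let $S_n=\{\gamma\in\mathrm{GL}_n(F):\gamma\bar\gamma=1\}$. A triple $y=(\gamma,u_1,u_2)\in S_n\times F_0^n\times(F_0^n)^*$ *matches* $x$ if $\gamma$ has characteristic polynomial $P$ and $u_2\gamma^au_1=\langle g^au,u\rangle$ for all $a$. Put
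$$V=F^n,\qquad V_1=F[\gamma]u_1,\qquad V_+=\bigcap_a\ker(u_2\gamma^a),\qquad V_-=V/V_1 .$$
For $I\subset\Sigma^{\rm in}$ let $D_-=\prod_{i\in I}P_i^{m_i}$ and $D_+=D/D_-$. A matching triple has *type $I$* if $\gamma$ has characteristic polynomial $D_\pm$ on $V_\pm$.

For such a triple let $L_1=O_F[\gamma]u_1$, and let $L_-\subset V_-$ be the lattice dual to
$$u_2O_F[\gamma]\cap V_-^*=u_2P_0(\gamma)O_F[\gamma].$$
Consider the conjugation-stable $O_F$-lattices $\Lambda\subset V$ with
$$\gamma\Lambda=\Lambda,\qquad u_1\in\Lambda,\qquad u_2(\Lambda)\subset O_F. \tag{2.2}$$
Let $l_1(\Lambda)$ and $l_2(\Lambda)$ be the lengths of $(\Lambda\cap V_1)/L_1$ and $L_-/\mathrm{im}(\Lambda)$.

The next lemma uses a pencil of polynomials, as in [Z21, §4].

**Lemma 2.1.** *For $b\in\varpi O_F$ put $r=(1+buu^*)(1+\bar buu^*)^{-1}$ and $x^b=(gr,u)$. For $y$ matching $x$ put $\sigma=1+bu_1u_2$ and $y^b=(\sigma\gamma\bar\sigma^{-1},u_1,u_2)$.*

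(i) *The pair $x^b$ is semisimple, with the same $\mathbb V_0$, $\beta_i$ and $\lambda_i$ as $x$. It is strongly semisimple for a suitable $b$.*

(ii) *The map $y\mapsto y^b$ is an equivariant bijection between the triples of type $I$ for $x$ and for $x^b$. It preserves the set of lattices (2.2) and the functions $l_1,l_2$.*

*Proof.* The element $r$ is unitary, preserves $O_F[g]u$, and is trivial on $u^\perp$. The operation is inverted by another of the same kind. This gives the first assertion.

We have $r=1+c\,uu^*$ with $c=(b-\bar b)/(1+\bar b\langle u,u\rangle)$, and $c$ takes infinitely many values. The new $P_0$ is $P_0-cR$, where $R=u^*\mathrm{adj}(T-g_0)gu$. Since $gu$ and $u^*$ are cyclic, $R$ is prime to $P_0$. So only finitely many members of the pencil have a multiple root or a root in common with $D$.

The triple $y^b$ has the invariants of $(\gamma\bar\sigma^{-1}\sigma,u_1,u_2)$, so it matches $x^b$. The operators $\sigma,\bar\sigma$ are trivial on $V_+$ and $V_-$. They preserve $L_1$, $u_2O_F[\gamma]$, and every lattice satisfying the last two conditions of (2.2). Applying this also to the inverse operation gives (ii). ∎

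### 2.4. Orbital integrals

**Lemma 2.2.** *The triples of type $I$ form a single $\mathrm{GL}_n(F_0)$-orbit $y_I$. The series $\sum_\Lambda X_1^{l_1(\Lambda)}X_2^{l_2(\Lambda)}$ becomes a polynomial after multiplication by $\prod_i\prod_{a=1}^{m_i}(1-z_{i,a})$, where*
$$z_{i,a}=Q_i^{a-1}X_1^{af_i}\quad(i\notin I),\qquad z_{i,a}=Q_i^{a-1}X_2^{af_i}\quad(i\in I).$$

*Proof.* By Lemma 2.1 we may take $x$ strongly semisimple. Then $V=V_{(0)}\oplus\bigoplus V_{(i)}$ according to the factors of $P$. On $V_{(0)}$ the vector $u_1$ is cyclic and $u_2$ is determined by the invariants. For $i\notin I$ the summand is $F[T]/(P_i^{m_i})$, with $\gamma=T$, $u_1=1$, $u_2=0$ and $\bar T=T^{-1}$. For $i\in I$ it is the transpose of this. This proves existence and uniqueness.

The semisimple part of $\gamma$ makes $V_{(i)}$ a free $E_i$-module. On it $\gamma=\lambda_i\exp(\delta N_i)$, where $\delta\in F^\times$ has trace zero and $N_i$ is a regular nilpotent defined over $E_{0,i}$. Let $B=\prod B_i$ be the Borel subgroup of $M=\prod\mathrm{GL}_{m_i}(E_{0,i})$ determined by the $N_i$.

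A fixed multiple of $\prod O_{E_i}$ lies in $O_F[\gamma]$. So every lattice (2.2) is at bounded distance from a direct sum of $O_{E_i}$-lattices and a lattice in $V_{(0)}$. The last is bounded on both sides by the conditions on $u_1,u_2$. Hence the lattices lie in finitely many $M$-orbits, and so in finitely many $B$-orbits.

For $i\notin I$ use the basis $N_i^{m_i-1}u_1,\dots,u_1$ of $V_{(i)}$. Consider pairs $(N,w)$ with $N$ strictly upper triangular. Let $b_{i,1},\dots,b_{i,m_i-1}$ be the superdiagonal entries of $N$, and let $b_{i,m_i}$ be the last coordinate of $w$. The map $h\mapsto(hN_ih^{-1},hu_1)$ identifies $B_i$ with the set where all $b_{i,a}\neq0$. We have $\det h=\prod_ab_{i,a}^a$, and right Haar measure becomes $\prod_a|b_{i,a}|^{-a}$ times additive measure. For $i\in I$ do the same on the dual space.

Sum over one $B$-orbit of lattices and integrate out the other coordinates. The result is a Laurent monomial in $X_1,X_2$ times
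$$\int\psi(b)\prod_{i,a}z_{i,a}^{\mathrm{ord}\,b_{i,a}}\,d^\times b \tag{2.3}$$
for a Schwartz function $\psi$. This Tate integral has the asserted denominator. ∎

Let $\mathrm O(y_I,X)$ be the value of this rational function at $(X_1,X_2)=(X,X^{-1})$. It regularizes the twisted orbital integral of the unit function at $y_I$.

**Definition 2.3.** Put $\nu_i=f_i\epsilon_i-m_i\,\mathrm{val}\,\mathrm N_{E_i/F}(D^{[i]})$ and $\nu(I)=\sum_{i\in I}\nu_i$. Define
$$\mathbf O(x,X)=\prod_{j\ \rm split}(1-X^{f_j})\sum_{I\subset\Sigma^{\rm in}}X^{\nu(I)}\,\mathrm O(y_I,X),\qquad \mathrm{Orb}(x,s)=\mathbf O(x,-q^s).$$

By Lemma 2.2 there is no pole at $s=0$. The derivative there is $\partial\mathrm{Orb}(x)=-\mathbf O'(x,-1)\log q$. For regular semisimple $x$, the function $\mathrm{Orb}(x,s)$ is the orbital integral of [Z21] times its transfer factor, up to an integral power of $q^s$.

## 3. AFL for semisimple elements

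### 3.1. The Rapoport–Zink space

We recall three standard facts. For general $F_0$, see [ACZ] and [M1] for the relative theory.

**(a) Deformations** ([KR, §3]). The de Rham realization gives a bundle $\mathcal H$ of rank $n$ with Hodge line $\ell$. Put $\mathcal L=\ell^\vee$. The two summands of the Lie algebra of the universal group are $\mathcal H/\ell$ and $\mathcal L$, and $T_{\mathcal N}=\mathcal L\otimes\mathcal H/\ell$.

If $w$ lifts modulo a square-zero ideal $\mathfrak a$, then $\mathcal Z(w)$ is the zero locus of an obstruction $o(w)\in\mathfrak a\mathcal L$. This is $O_F$-linear in $w$ and functorial in the $p$-divisible group. In particular $\mathcal O(\mathcal Z(w))|_{\mathcal Z(w)}=\mathcal L$.

**(b) The reduced locus** ([VW], [KR, §4], [LZ, §2]). The vectors which lift at a point of $\mathcal N(\bar k)$ form a vertex lattice. The locus where a lattice of full rank lifts is a proper scheme. Over any quasi-compact scheme mapping to $\mathcal N$, some lattice of full rank lifts.

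**(c) Periods** ([RZ, Ch. 5]). The line $\ell$ defines an étale map $\mathrm{per}:\mathcal N_\eta\to\mathbb P(\mathbb V\otimes_F\breve F)$. Its image carries a local system of split hermitian spaces, and $\mathcal N_\eta$ parametrizes the self-dual lattices in it. A quasi-homomorphism lifts up to isogeny exactly where it respects the Hodge filtration. Thus $w$ is a section of the local system along the hyperplane $w^*(\ell)=0$, and $\mathcal Z(w)_\eta$ is the locus over this hyperplane where $w$ lies in the lattice.

We use the intersection theory of Appendix A. It provides groups $\mathrm{Ch}^H_d$ of invariant vertical cycles, and Chern classes for *framed* bundles, which include all subquotients of $T_{\mathcal N}$ and $\mathcal L$. The degree of a zero-cycle is
$$\deg_H\sum_z n_z[z]=\sum_{z\bmod H}\frac{n_z}{\mathrm{vol}(H_z)}.$$
For framed bundles $\mathcal Q,\mathcal Q'$ of rank $r$ identified after inverting $\varpi$, there is a vertical class $\tilde c_r(\mathcal Q,\mathcal Q')$ refining $c_r(\mathcal Q)-c_r(\mathcal Q')$.

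### 3.2. Horizontal components

Let $\beta$ be a block and let $\mathbb V_n=\mathbb W\oplus\mathbb U$ be an orthogonal decomposition. Let $\mathbb P_\beta$ be the variety of $E$-stable lines in $\mathbb W\otimes_F\breve F$. Geometrically it is a disjoint union of copies of $\mathbb P^{m-1}$. Over $\mathrm{per}^{-1}(\mathbb P_\beta)$ both $\mathbb U$ and $E$ lift up to isogeny.

If $\beta$ is split, this preimage is empty. Indeed, the primitive idempotent of $E$ fixing $\ell$ would cut out a group of relative height $2r$ and dimension $r-1$, whereas its reduction has relative slope $1/2$.

Let $\beta$ be inert. The local system is the sum of $\mathbb U$ and a system of $E$-hermitian spaces. Since $f$ is odd and the sum is split, the fibers of the second summand are isomorphic to the space $W$ of rank $m$ which is not isomorphic to $\mathbb W$. Give $G_\beta=\mathrm U(W)$ the measure (2.1). Level structures define a tower $(\mathcal M_K)_{K\subset G_\beta}$ with an action of $H_\beta\times G_\beta$, and
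$$\mathrm{per}^{-1}(\mathbb P_\beta)=\coprod_{\Lambda\bmod G_\beta}\mathcal M_{K_\Lambda}. \tag{3.1}$$
Here $\Lambda$ runs over the self-dual $O_F$-lattices in $W\oplus\mathbb U$, and $K_\Lambda$ is its stabilizer. Write $j_\Lambda:\mathcal M_K\to\mathcal N_{n,\eta}$ for the resulting map when $K\subset K_\Lambda$.

The tower does not depend on $(n,\mathbb U)$. Any two decompositions become conjugate after applying the embeddings $\mathcal N_n\subset\mathcal N_{n+1}$, and $\mathrm U(\mathbb U)$ acts trivially on the second summand.

A *model* of level $K$ is a flat normal formal scheme $\mathcal X$, with continuous $H_\beta$-action and generic fiber $\mathcal M_K$, on which some $j_\Lambda$ extends to a locally projective morphism.

**Lemma 3.1.** *Every $j_\Lambda$ extends on some model, and any two models are dominated by a third through locally projective morphisms.*

*Proof.* Consider the closed formal subscheme where $\Lambda\cap\mathbb U$ and $\varpi^NO_E$ lift, for large $N$. Its generic fiber contains $\mathcal M_{K_\Lambda}$ as an open and closed subset. The normalization of its flat part has the same connected components as its generic fiber [dJ, §7.3]. So a union of these components is a model.

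Given two models, we may assume that they map to the same $\mathcal N$. Let $\mathrm{Hk}\subset\mathcal N\times\mathcal N$ be the locus where $\varpi^N$ times the quasi-isogeny between the framings lifts to an isogeny. It is locally projective over both factors, since the isogeny is determined by its kernel. Apply the same procedure to $\mathcal M_{K_1\cap K_2}$ inside $\mathcal X_1\times_{\mathcal N}\mathrm{Hk}\times_{\mathcal N}\mathcal X_2$. ∎

On a model, let $\mathcal H_\beta\subset\mathcal H[1/\varpi]$ be the eigenspace of $E$ containing $\ell$. Put
$$\mathcal L_\beta=\mathcal L[1/\varpi],\qquad \mathcal T_\beta=\mathcal L_\beta\otimes\mathcal H_\beta/\ell,\qquad \mathcal Q_\beta=\mathcal T_\beta\oplus\mathcal L_\beta .$$
The quasi-isogenies in the proof show that these do not depend on $\Lambda$. A *lattice* in one of them is a framed equivariant bundle on a model which spans it after inverting $\varpi$. An example is $\mathcal L_\Lambda=j_\Lambda^*\mathcal L$. On a model of level $K$ write $\deg^\circ=\mathrm{vol}(K)\deg$.

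**Definition 3.2.** A *height* for $\beta$ is a $\mathbb Q_p$-valued function on the lattices in $\mathcal Q_\beta$, invariant under pull-back to finer models and under $G_\beta$, such that
$$\mathrm{ht}_\beta(\mathcal Q)-\mathrm{ht}_\beta(\mathcal Q')=\deg^\circ\bigl(\tilde c_m(\mathcal Q,\mathcal Q')\cap[\mathcal X]\bigr).$$

Heights exist and are unique up to an additive constant. Without the $G_\beta$-invariance this follows from Lemma 3.1 and Lemma A.4(i). The group $G_\beta$ then acts on the solutions through a homomorphism to $\mathbb Q$ with open kernel. This is trivial, because $G_\beta$ is generated by compact subgroups. We fix the constant in Definition 5.3 and call the result the *canonical height*.

For a lattice $\mathcal T$ in $\mathcal T_\beta$ put
$$\chi_\beta=\deg^\circ\bigl(c_{m-1}(\mathcal T)\cap\mathrm{div}\,\varpi\bigr).$$
By Lemma A.4(ii), applied to the principal divisor $\mathrm{div}\,\varpi$, this is independent of $\mathcal T$. Lemma A.4(iii), on a fine enough model, gives
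$$\mathrm{ht}_\beta\bigl((1\oplus c)\mathcal Q\bigr)=\mathrm{ht}_\beta(\mathcal Q)-\mathrm{val}(c)\chi_\beta\qquad(c\in E^\times). \tag{3.2}$$

### 3.3. Intersection numbers

Let $x$ be semisimple. The intersection $Y=\mathcal Z(u)\cap\mathcal N^g$ is the inverse image of the diagonal under $(1,g):\mathcal Z(u)\to\mathcal N\times\mathcal N$. So the normal cone $C_Y\mathcal Z(u)$, of dimension $n-1$, embeds in $T_{\mathcal N}|_Y$. Let $C^{\rm vert}$ be the vertical part of its cycle.

On $Y_\eta$ the line $\ell$ is $g$-stable and orthogonal to $\mathbb V_0$, so it lies in some $\mathbb P_{\beta_i}$. By (3.1), the corresponding part of $Y_\eta$ is indexed by
$$\mathrm{Lat}_i(x)=\{\Lambda\subset W_i\oplus\mathbb W_i^\perp\ \text{self-dual}:\ g\Lambda=\Lambda,\ u\in\Lambda\},$$
where $g$ acts on $W_i$ by $\lambda_i$. The group $G_{x,i}=G_{\beta_i}\times\prod_{j\ne i}H_{\beta_j}$ has finitely many orbits on this set.

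On a model for $\Lambda$, define $\theta_i:T_{\mathcal N}[1/\varpi]\to\mathcal Q_{\beta_i}$ by the projection to $\mathcal H_{\beta_i}$ and the linear form
$$D^{[i]}\cdot u^*\circ\mathrm{adj}(\lambda_i-g_0) \tag{3.3}$$
on the summand $\mathbb V_0\otimes\mathcal O$ of $\mathcal H[1/\varpi]$. Here elements of $E_i$ are viewed as functions through their action on $\ell$.

The form (3.3) is non-zero because $u^*$ is cyclic, and it kills $(g_0-\lambda_i)u^\perp$. So $\theta_i$ identifies $\mathcal Q_{\beta_i}$ with the excess bundle, the quotient of $T_{\mathcal N}$ by the normal bundle of $Y_\eta$ in $\mathcal Z(u)_\eta$. After passing to a closure in a Grassmann bundle, $\mathcal Q_\Lambda=\theta_i(T_{\mathcal N})$ is locally free, and hence a lattice.

**Definition 3.3.** With the canonical heights, put
$$\mathrm{Int}(x)=\deg_{H_x}0^!\,C^{\rm vert}+\sum_{i\in\Sigma^{\rm in}}\ \sum_{\Lambda\in G_{x,i}\backslash\mathrm{Lat}_i(x)}\frac{\mathrm{ht}_{\beta_i}(\mathcal Q_\Lambda)}{\mathrm{vol}(\mathrm{Stab}\,\Lambda)} .$$

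For regular semisimple $x$, the intersection $Y$ is a proper scheme and only the first term is present. Filtering by powers of the ideal of $Y$ and applying Riemann–Roch identifies it with the Euler characteristic used in [Z21].

**Lemma 3.4.** *In the notation of Lemma 2.1, $\mathrm{Int}(x^b)=\mathrm{Int}(x)$.*

*Proof.* Over $\mathcal Z(u)$ the element $r$ lifts to an automorphism. So $gr$ and $g$ define the same map $\mathcal Z(u)\to\mathcal N$, and the cones agree. Also $r$ preserves every self-dual lattice containing $u$. Finally $u^*\mathrm{adj}(A+wu^*)=u^*\mathrm{adj}(A)$ for any $A$ and $w$, so (3.3) is unchanged. ∎

### 3.4. The main theorem

**Theorem 3.5.** *Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields with $p$ odd, and let $n\geq1$. For every semisimple $x=(g,u)\in\mathrm U(\mathbb V_n)\times\mathbb V_n$ with $u\neq0$, the number $\mathrm{Int}(x)$ is rational, $\mathrm{Orb}(x,0)=0$, and*
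$$\partial\mathrm{Orb}(x)=-\mathrm{Int}(x)\cdot\log q .$$

**Remark 3.6.** Taking for $u$ the special vector $u_0$ of norm one gives the group version, since then $Y=\Delta\cap(1\times g)\Delta$ in $\mathcal N_{n-1}\times\mathcal N_n$. A pair $(g,0)$ is covered by $(g\oplus1,u_0)$ in rank $n+1$, for which $Y=\mathcal N_n^g$.

**Example 3.7.** Let $g=1$, $n=m+1\ge2$ and $r=\mathrm{val}\langle u,u\rangle$, so that $Y=\mathcal Z(u)$. Let $N$ be the least odd integer $\ge r$. Then
$$\mathbf O(x,X)=A(X)+X^NA(X^{-1}),\qquad A(X)=\frac{\sum_{j=0}^r(q^mX^{m+1})^j}{\prod_{a=1}^m(1-q^{a-1}X^a)}.$$
The theorem gives $\mathrm{Int}(x)=2A'(-1)+NA(-1)$. For $n=r=2$ this is $2-2q^2$.

# Part 2. $p$-adic limits

Throughout this part $x$ is strongly semisimple. We fix a block $\beta=\beta_i$ of $x$ and put
$$x_k=(g,u+\varpi^kv),\qquad k\gg0 .$$
This pair is semisimple, with $\mathbb V_0\oplus Ev$ in place of $\mathbb V_0$. The block $\beta$ is replaced by $\beta'$, or disappears if $m=1$.

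## 4. Limits of orbital integrals

### 4.1. The case of unitary groups

**Lemma 4.1.** *Let $\beta$ be any block. Let $\varphi:\mathbb W\to\mathbb Q_p$ be continuous, compactly supported and invariant under an open subgroup of $H=H_\beta$. Put*
$$A_k(\varphi)=\int_{H_v\backslash H}\varphi(\varpi^kh^{-1}v)\,dh .$$
*If $\beta$ is split with $m=1$, then $A_{k+1}(\varphi)-A_k(\varphi)\approx2e\,\varphi(0)$. Otherwise $A_k(\varphi)\approx\varphi(0)$.*

*Proof.* If $\varphi$ is $K$-invariant, the integral is a finite sum with weights $\mathrm{vol}(K)/\mathrm{vol}(H_v\cap hKh^{-1})$. These have bounded denominators, as $H_v$ has finitely many classes of maximal compact subgroups. By uniform approximation we may therefore take $\varphi$ locally constant. The case $m=1$ is then immediate.

Let $m\ge2$. Up to a constant, $A_k$ is $Q^{2ek(m-1)}$ times the fiber integral for the norm map over $\varpi^{2k}$. The norm map is a submersion away from $0$. So if $\varphi(0)=0$, the fiber integral is eventually constant and $A_k(\varphi)\approx0$.

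It remains to treat $\mathbf 1_L$, for $L$ the lattice of §2.1 with stabilizer $K$. Sorting vectors by divisibility gives
$$A_k(\mathbf 1_L)=\frac{\mathrm{vol}\,K}{\mathrm{vol}\,K_v}\Bigl(1+d\sum_{j=1}^{ek}Q^{2j(m-1)}\Bigr).$$
Here $d$ is the number of isotropic vectors outside the radical of $L/\pi L$, divided by the number of vectors of norm one. Thus $d=1+Q^{1-m}$ in the split case and $d=1-(-Q)^{1+\epsilon-m}$ in the inert case. The bracket tends to
$$\frac1{1-Q^{m-1}},\qquad\frac1{1+(-Q)^{m-1}},\qquad\frac{1-(-Q)^m}{1-Q^{2m-2}}$$
in the split case and in the inert cases $\epsilon=0,1$ respectively. By (2.1) this is $\mathrm{vol}\,K_v/\mathrm{vol}\,K$. ∎

### 4.2. The case of general linear groups

Write $\partial(x)=\mathbf O'(x,-1)$.

**Proposition 4.2.** *Suppose that $\mathbf O(x_k,-1)=0$ for large $k$. Then $\mathbf O(x,-1)=0$, and:*

(i) *if $\beta$ is inert, $\partial(x_k)\approx\partial(x)+\alpha\,(k+\mathrm{val}\,P^{[i]})$ for a constant $\alpha$;*

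(ii) *if $\beta$ is split and $m\ge2$, $\partial(x_k)\approx\partial(x)$;*

(iii) *if $\beta$ is split and $m=1$, $\partial(x_{k+1})-\partial(x_k)\approx2e\,\partial(x)$.*

*Proof.* Put $\xi=\varpi^{2k}(v,v)$, and take $y_I$ as in the proof of Lemma 2.2. If $i\notin I$, add to $u_2$ the form $w\mapsto\mathrm{tr}_{E/F}(\xi w_m)$ on $V_{(i)}$, where $w_m$ is the last coordinate. If $i\in I$, make the transposed change: add to $u_1$ the vector $w$ with $P_i(\gamma)w=0$ and $u_2(aw)=\mathrm{tr}_{E/F}(a\xi)$. The new triple matches $x_k$. It has type $I$ if $m\ge2$, and type $I\smallsetminus\{i\}$ if $m=1$.

*Step 1: the exponents.* Mark the new quantities with a prime, and put $l=l_1-l_2$. For a polynomial $R$ let $\rho(R)=\mathrm{val}\,\mathrm N_{E/F}R(\lambda_i)$, and let $d=\rho(dP_i/dT)$. From the definition,
$$\nu_j'-\nu_j=\rho(P_j^{m_j})\quad(j\ne i),\qquad \nu_i'-\nu_i=(2m-1)d+\rho(D/P_i^m)-\mathrm{val}\,\mathrm N_{E/F}(v,v),$$
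where $\nu_i'=0$ if $m=1$.

If $i\notin I$, then $L_1$ is unchanged and the dual of $L_-$ is multiplied by $P_i(\gamma)$. So $l'-l=-\rho(D_-)$.

Let $i\in I$. Then $L_1'\cap V_1=P_i(\gamma)L_1$, the image of $L_1'$ in $V_-$ is $O_F[\lambda_i]w$, and $L_-'$ is the image of $L_-$. Moreover
$$L_-\cap Ew=\Bigl(\xi P_0(\lambda_i)\frac{dP_i}{dT}(\lambda_i)\Bigr)^{-1}O_F[\lambda_i]w .$$
So $l'-l=\rho(P_0D_+)+\mathrm{val}\,\mathrm N_{E/F}\xi+\rho(P_0)+d$.

Adding up, $\nu(I)+l$ is unchanged when $i\notin I$. When $i\in I$ it increases by the even integer
$$\mu_k=2[E:F]\,(k+\mathrm{val}\,P^{[i]}).$$

*Step 2: the Tate integral.* For the new triple, the function $\psi$ in (2.3) acquires the extra argument $\xi/b$, where $b=b_{i,m}$. If $i\in I$ the weights also change by powers of $X_1X_2$, which disappear on specializing. Suppress the other variables and put $z=z_{i,m}$. For small $\xi$ we have the identity of rational functions
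$$\int\psi(b,\xi/b)z^{\mathrm{ord}\,b}d^\times b=\int\psi(b,0)z^{\mathrm{ord}\,b}d^\times b+z^{\mathrm{ord}\,\xi}\int\psi(0,b)z^{-\mathrm{ord}\,b}d^\times b .$$
The first term gives the integral for $y_I$. If $m\ge2$, the second has the factor $Q^{(m-1)\mathrm{ord}\,\xi}$. Its contribution to the value and derivative of $\mathbf O(x_k,X)$ at $-1$ therefore tends to zero. If $m=1$ and $\beta$ is inert, the second term gives the integral for $y_{I\cup\{i\}}$, with the exponent found in Step 1.

Write $\mathbf O(x,X)=\mathbf O^++\mathbf O^-$, where $\mathbf O^-$ collects the terms with $i\in I$. In cases (i) and (ii) we obtain
$$\mathbf O(x_k,X)=\mathbf O^++X^{\mu_k}\mathbf O^-+R_k,\qquad R_k(-1)\approx R_k'(-1)\approx0 .$$
This proves these cases, since $\mathbf O^-=0$ in case (ii).

In case (iii) we obtain $\mathbf O(x_k,X)=\mathbf O(x,X)/(1-X^f)+X^{2efk}C(X)$, with $C$ independent of $k$. Hence
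$$\mathbf O(x_{k+1},X)-X^{2ef}\,\mathbf O(x_k,X)=\frac{1-X^{2ef}}{1-X^f}\,\mathbf O(x,X).$$
The fraction equals $2e$ at $X=-1$. Take the value and then the derivative there. ∎

## 5. Limits of intersection numbers

### 5.1. Vertical curves

Let $C$ be an irreducible vertical curve with open stabilizer on an $H$-space (§A.1). For $w\in\mathbb V$ put $\Phi_C(w)=\deg(\mathcal Z(w)\cdot C)$. If $w$ lifts on $C$, in particular if $w=0$, this means $\deg(c_1(\mathcal L)\cap C)$.

**Lemma 5.1.** *The function $\Phi_C:\mathbb V\to\mathbb Q_p$ is continuous and compactly supported.*

*Proof.* The support is compact by §3.1(b). If $C$ is proper over $\bar k$, a lattice lifts on $C$, and $\Phi_C$ is invariant under translation by it.

Otherwise normalize, so that $C=\mathrm{Spf}\,\bar k[[t]]$. By §3.1(b), $\Phi_C$ is locally constant near any vector which does not lift on $C$. It is also invariant under translation by the vectors which do lift. So it suffices to let $w\to0$ through vectors which do not lift. Then $M=\Phi_C(w)$ tends to $+\infty$, and $o(w)$ generates $t^M\mathcal L/t^{2M}\mathcal L$.

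Let $\mathcal A\subset\mathrm{End}(\mathbb V)$ be the $O_F$-span of the stabilizer of $C$. Choose an open subgroup $H_1\subset1+\varpi\mathcal A$ of the stabilizer acting trivially modulo $t^2$. All vectors in $\mathcal Aw$ lift modulo $t^M$, and $\varpi=0$ on $C$. Hence
$$h\cdot o(w)=o(hw)=o(w)\qquad(h\in H_1).$$
Let $s$ be an invariant rational section of $\mathcal L^{N}$ on $C$, and let $\tilde o$ lift $o(w)$. Then $\phi=\tilde o^{N}/s$ has order $N(M-\Phi_C(0))$ and satisfies $h\phi/\phi\equiv1\bmod t^M$. By Lemmas A.2 and A.3, this order tends to zero $p$-adically. ∎

### 5.2. Horizontal components

Let $\beta$ be any inert block, and keep the notation of §3.2. Let $\mathcal T$ be a lattice in $\mathcal T_\beta$, on a model $\mathcal X$ of level $K$ to which $j_\Lambda$ extends. For $w\in\mathbb U$ and $z\in Ev$ we define a number $\mathsf h_\Lambda(\mathcal T;w,z)$.

If $z=0$ and $w\in\Lambda$, it is $\mathrm{ht}_\beta(\mathcal T\oplus\mathcal L_\Lambda)$.

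Otherwise $\mathcal D=j_\Lambda^*\mathcal Z(w+z)$ is a Cartier divisor, which is vertical if $z=0$ or $m=1$. In the remaining case, §3.1(c) shows that its horizontal part is $\sum_y\mathcal D_y$. Here $y$ runs over the $K$-orbits in $W$ with $(y,y)=(z,z)$ and $w+y\in\Lambda$, and the normalization of $\mathcal D_y$ is a model for $\beta'$ of level $K_y$. On it, the orthogonal projection and $z^*$ identify $\mathcal T_\beta$ with $\mathcal Q_{\beta'}$. We put
$$\mathsf h_\Lambda(\mathcal T;w,z)=\deg^\circ\bigl(c_{m-1}(\mathcal T)\cap\mathcal D^{\rm vert}\bigr)+\sum_y\frac{\mathrm{vol}\,K}{\mathrm{vol}\,K_y}\,\mathrm{ht}_{\beta'}(\mathcal T|_{\mathcal D_y}), \tag{5.1}$$
the degree being taken modulo the stabilizer of $z$ in $H_\beta$.

These numbers are unchanged on finer models. In all cases Lemma A.4 gives
$$\mathsf h_\Lambda(\mathcal T;w,z)-\mathsf h_\Lambda(\mathcal T';w,z)=\deg^\circ\bigl(\mathcal Z(w+z)\cdot\tilde c_{m-1}(\mathcal T,\mathcal T')\cap[\mathcal X]\bigr). \tag{5.2}$$
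Put $\kappa=\chi_\beta-\chi_{\beta'}$, with $\chi_{\beta'}=0$ if $m=1$.

**Proposition 5.2.** *Fix heights for $\beta$ and, if $m\ge2$, for $\beta'$. There is a constant $b_\beta\in\mathbb Q_p$ such that, for all $n,\mathbb U,\Lambda,\mathcal T$ and $w$,*
$$\mathsf h_\Lambda(\mathcal T;w,\varpi^kv)\approx\mathsf h_\Lambda(\mathcal T;w,0)+\mathbf 1_\Lambda(w)\,(b_\beta+\kappa k).$$

*Proof.* To a datum $d=(\Lambda,w,j)$ with $j\in\mathbb Z$ attach the function $\phi_d(y)=\mathbf 1_\Lambda(w+\varpi^jy)$ on $W$, and the sequence
$$\delta_d(k)=\mathsf h_\Lambda(\mathcal T;w,\varpi^{k+j}v)-\mathsf h_\Lambda(\mathcal T;w,0)-\phi_d(0)\,\kappa\,(k+j).$$
We consider sequences modulo $\approx$. Then $\delta_d$ is independent of $\mathcal T$, by (5.2) and Lemmas 5.1 and 4.1.

*Step 1: the $\phi_d$ span the Schwartz functions on $W$.* Let $y_0+L$ be a coset of an $O_F$-lattice. Choose $j$ such that $M=\varpi^jL$ is integral and $\varpi^jy_0\in M^\vee$. Let $\mathbb U$ be $W$ with its $F$-hermitian form negated. Then
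$$\Lambda=\{(a,b)\in M^\vee\oplus M^\vee:a-b\in M\}$$
is self-dual, and $w=\varpi^jy_0\in\mathbb U$ gives $\phi_d=\mathbf 1_{y_0+L}$.

*Step 2: if $\sum n_d\phi_d$ vanishes on the cone $(y,y)=0$, then $\sum n_d\delta_d\approx0$.* We may take $n_d\in\mathbb Z$, and work on one model $\mathcal X$ with one lattice $\mathcal T$. For $z\in\mathbb W\smallsetminus0$ put
$$\mathcal D_d(z)=j_\Lambda^*\mathcal Z(w+\varpi^jz),\qquad\mathcal V(z)=\sum n_d\mathcal D_d(z).$$
By hypothesis, $\mathcal V(z)$ is vertical when $(z,z)$ is small and non-zero. Put $\mathcal L_d=\varpi^{-j}\mathcal L_\Lambda$. Fix one datum $*$ with $\phi_*(0)=1$, if there is any, and define
$$\mathcal V(0)=\sum_{\phi_d(0)=0}n_d\,j_\Lambda^*\mathcal Z(w)+\sum_{\phi_d(0)=1}n_d\,[\mathcal L_d:\mathcal L_*].$$

We use (3.2) twice. Replacing $(\varpi^{k+j}v)^*$ by $(\varpi^kv)^*$ in the identification used in (5.1) adds $j\chi_{\beta'}A_k(\phi_d)\approx j\chi_{\beta'}\phi_d(0)$, by Lemma 4.1 for $W$. Replacing $\mathcal L_\Lambda$ by $\mathcal L_d$ adds $j\chi_\beta\phi_d(0)$ to the term with $z=0$. These changes account for the term $\phi_d(0)\kappa j$ in $\delta_d$. After them the horizontal terms cancel in the sum. Since $\sum n_d\phi_d(0)=0$, we get
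$$\sum n_d\delta_d(k)\approx\deg^\circ\bigl(c_{m-1}(\mathcal T)\cap\mathcal V(\varpi^kv)\bigr)-\deg^\circ\bigl(c_{m-1}(\mathcal T)\cap\mathcal V(0)\bigr). \tag{5.3}$$

Let $R$ be the completed local ring of $\mathcal X$ at a closed point. We claim that $\mathcal V(z)=\mathcal V(0)$ on $\mathrm{Spec}\,R$ for all small anisotropic $z$.

Let $f_d$ be an equation of $\mathcal D_d(z)$. If $\phi_d(0)=0$, we may choose $f_d$ tending to an equation of $\mathcal Z(w)$ as $z\to0$. If $\phi_d(0)=1$, then $f_d\to0$, and we compare it with $f_*$.

For large $N$ there is a homomorphism from the $p$-divisible group of $*$ to that of $d$ inducing $\varpi^{N+j_d-j_*}$ on $\mathbb W$. On the lines $\mathcal L$ it acts by an element $a\in R$ with $\mathrm{div}(a/\varpi^N)=[\mathcal L_d:\mathcal L_*]$. Apply §3.1(a) to this homomorphism modulo $f_*^2$, and to multiplication by $\varpi^N$ modulo $f_d^2$. This gives two equations for $\mathcal D_d(\varpi^Nz)$, of the forms
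$$f_*\cdot(a+f_*r_1)\qquad\text{and}\qquad f_d\cdot(\varpi^N+f_dr_2),\qquad r_1,r_2\in R.$$
So $\mathcal D_d(z)-\mathcal D_*(z)$ is the divisor of $(a+f_*r_1)/(\varpi^N+f_dr_2)$. Altogether
$$\mathcal V(z)=\mathrm{div}(G_z/G_z'),\qquad G_z\to G_0\ne0,\quad G_z'\to G_0'\ne0\ \text{ in }R,\qquad \mathcal V(0)=\mathrm{div}(G_0/G_0').$$

Ideals of $R$ are closed. So for small $z$, the orders of $G_z,G_z'$ along the vertical primes are bounded by those of $G_0,G_0'$. The vertical divisor $\mathcal V(z)$ therefore takes finitely many values. Let $\mathcal V$ be a value taken for arbitrarily small $z$, and choose $M$ with $\mathfrak b=\varpi^MR(-\mathcal V)\subset R$. From $\varpi^MG_z\in G_z'\mathfrak b$ we get $\varpi^MG_0\in G_0'\mathfrak b$, that is, $\mathcal V(0)\ge\mathcal V$. The opposite inequality follows by symmetry. This proves the claim.

For an irreducible component $\Gamma$ of the special fiber of $\mathcal X$, let $\varphi_\Gamma(z)$ be its multiplicity in $\mathcal V(z)$. Suppose that $\Gamma\subset\mathcal D_d(z)$ for some $z\ne0$. Then a multiple of $z$ lifts on $\Gamma$. Its translates by the open stabilizer of $\Gamma$ span $\mathbb W$ over $E$. So a lattice of full rank lifts on $\Gamma$, and $\Gamma$ is proper over $\bar k$.

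For non-proper $\Gamma$, it follows that $\varphi_\Gamma$ vanishes off $0$, and also at $0$ by the claim. For proper $\Gamma$, the function $\varphi_\Gamma$ has bounded support and is locally constant off $0$, by §3.1(b) applied to thickenings of $\Gamma$. By the claim it is locally constant at $0$ too. Thus the right side of (5.3) is a finite linear combination, with fixed coefficients, of terms $A_k(\varphi_\Gamma)-\varphi_\Gamma(0)$. It tends to zero by Lemma 4.1.

*Step 3: conclusion.* By Steps 1 and 2, $\phi_d\mapsto\delta_d$ extends to a linear map $\delta$ on the Schwartz functions on the cone. It is $G_\beta$-invariant because the heights are. By construction $\delta(\phi(\varpi\,\cdot))(k)\approx\delta(\phi)(k+1)$.

Suppose that $W$ is isotropic, so $m\ge2$. Its non-zero isotropic vectors form one orbit, with an invariant measure $\mu$. So on the functions with $\phi(0)=0$ we have $\delta(\phi)\approx\mu(\phi)\delta_0$ for a single sequence $\delta_0$. Since $\mu(\phi(\varpi\,\cdot))=Q^{2e(m-1)}\mu(\phi)$, we get
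$$\delta_0(k+1)\approx Q^{2e(m-1)}\delta_0(k).$$
This forces $\delta_0\approx0$.

Whether or not $W$ is isotropic, it follows that $\delta(\phi)\approx\phi(0)\delta_1$, with $\delta_1(k+1)\approx\delta_1(k)$. Such a sequence converges in $\mathbb Q_p$, and its limit is $b_\beta$. ∎

Adding a constant to $\mathrm{ht}_\beta$ subtracts it from $b_\beta$.

**Definition 5.3.** The *canonical heights* are defined, by induction on $m$, by the condition $b_\beta=0$.

### 5.3. Decomposition of the intersection number

Since $x$ is strongly semisimple, $g$ is semisimple and $\mathbb V_0$ is a sum of blocks of rank one. Write $\mathbb V=\bigoplus_a\mathbb W_a$ for the resulting decomposition of the whole space. The centralizer of $g$ is $J=\prod_aH_{\beta_a}=J_0\times H_x$, with $J_0$ a torus. Put
$$J^a=\prod_{b\ne a}H_{\beta_b},\qquad c_a=\frac{P}{(T-\lambda_a)^{m_a}}\Big|_{T=\lambda_a}.$$

Let $C_g\subset T_{\mathcal N}$ be the normal cone of $\mathcal N^g$ in $\mathcal N$, and put $\mathfrak z=0^!C_g^{\rm vert}\in\mathrm{Ch}_1^J(\mathcal N^g)$.

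For inert $a$ and a $g$-stable self-dual lattice $\Lambda\subset W_a\oplus\mathbb W_a^\perp$, let $\mathcal T_\Lambda$ be the image of $T_{\mathcal N}$ in $\mathcal T_{\beta_a}$, on a model where it is locally free. Define $\mathsf h^\natural_\Lambda$ like $\mathsf h_\Lambda(\mathcal T_\Lambda;\cdot,\cdot)$, but with each height $\mathrm{ht}_\bullet$ replaced by $\mathrm{ht}_\bullet-\mathrm{val}(c_a)\chi_\bullet$.

**Lemma 5.4.** *Let $w$ be $u$ or $u+\varpi^kv$. Write $w=w^a+w_a$ with $w_a\in\mathbb W_a$ and $w^a\perp\mathbb W_a$. Then*
$$\mathrm{Int}(g,w)=\deg_{J_w}(\mathcal Z(w)\cdot\mathfrak z)+\sum_{a\ \rm inert}\ \sum_{\Lambda\bmod G_{\beta_a}\times J^a}\frac1{\mathrm{vol}(\mathrm{Stab}\,\Lambda)}\int_{J^a_w\backslash J^a}\mathsf h^\natural_\Lambda(h^{-1}w^a,w_a)\,dh .$$

*Proof.* Let $t$ be the parameter of the deformation to the cone $C_g$, and let $f$ be a local equation of $\mathcal Z(w)$. The closure of $\mathcal Z(w)\times\mathbb G_m$ meets $t=0$ in $C_Y\mathcal Z(w)$. Applying (A.1) to $t$ and $f$ gives an equality of cycles
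$$[C_Y\mathcal Z(w)]=\mathrm{div}(s).$$
Here $s$ is the rational section of $\mathcal O(\mathcal Z(w))$ on the cycle $[C_g]$ given by the tame symbols. It is $J_w$-invariant, and equals $f$ on components not lying over $\mathcal Z(w)$. The vertical components of $C_g$ therefore contribute $\deg_{J_w}(\mathcal Z(w)\cdot\mathfrak z)$.

By §3.1(c), $\mathcal N^g_\eta$ is smooth, and is the union of the pieces (3.1) with $g\Lambda=\Lambda$. On a model for $\Lambda$, the horizontal cone becomes the subbundle $N=\ker(T_{\mathcal N}\to\mathcal T_\Lambda)$. We show that its contribution, multiplied by $\mathrm{vol}(K)$, is $\mathsf h^\natural_\Lambda(w^a,w_a)$.

Suppose first that $\mathcal Z(w)$ cuts out a divisor $\mathcal D$ on the model. Then $\mathrm{div}(s)=N|_{\mathcal D}$, whose vertical part gives $c_{m_a-1}(\mathcal T_\Lambda)\cap\mathcal D^{\rm vert}$. Along $\mathcal D_y$, the scalar $\lambda_a$ is a simple eigenvalue of $g$ on $F[g]w$. So the form (3.3) for $(g,w)$ is $c_aw_a^*$ composed with the projection to $\mathcal H_{\beta_a}$. By (3.2), the horizontal terms of Definition 3.3 are those of $\mathsf h^\natural_\Lambda$.

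Suppose next that $w_a=0$ and $w\in\Lambda$. Then $s=df$ is a linear form on the normal bundle. On a finer model it maps $N$ onto $\mathcal L_\Lambda(-\mathcal V)$, for a vertical Cartier divisor $\mathcal V$. The vertical part of $\mathrm{div}(s)$ is $N|_{\mathcal V}$, which gives $c_{m_a-1}(\mathcal T_\Lambda)\cap\mathcal V$.

The normal bundle is embedded in $T_{\mathcal N}$ by $\lambda_a^{-1}g-1$, and $df$ is induced by $w^*$. The form (3.3) is $c_aw^*(\lambda_a-g)^{-1}$. So $\theta_a(N)=c_a\mathcal L_\Lambda(-\mathcal V)$, and $\mathcal Q_\Lambda$ is an extension of $\mathcal T_\Lambda$ by this line. Lemma A.4(iii) gives
$$\mathrm{ht}(\mathcal Q_\Lambda)+\deg^\circ\bigl(c_{m_a-1}(\mathcal T_\Lambda)\cap\mathcal V\bigr)=\mathrm{ht}(\mathcal T_\Lambda\oplus\mathcal L_\Lambda)-\mathrm{val}(c_a)\chi_{\beta_a},$$
as required.

Finally, a model of level $K$ has degree $[K_\Lambda:K]$ over its image. So the horizontal components together give the sum of $\mathsf h^\natural_\Lambda(w^a,w_a)/\mathrm{vol}(\mathrm{Stab}\,\Lambda)$, with orbits and stabilizers taken in $G_{\beta_a}\times J^a_w$. Grouping these into orbits of $G_{\beta_a}\times J^a$ gives the formula. ∎

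**Proposition 5.5.** *Assertions (i)–(iii) of Proposition 4.2 hold with $\mathrm{Int}$ in place of $\partial$, for some constant $\alpha'$ in place of $\alpha$.*

*Proof.* Represent $\mathfrak z$ by an invariant cycle $\sum n_C[C]$. The first term in Lemma 5.4 is the finite sum
$$\sum_{C\bmod J}\frac{n_C}{\mathrm{vol}\,J_C}\int_{J_w\backslash J}\Phi_C(h^{-1}w)\,dh .$$
For $a\ne i$ the component $w_a$ is independent of $k$. As a function of $w^a$, the number $\mathsf h^\natural_\Lambda(w^a,w_a)$ is periodic under $\Lambda\cap\mathbb W_a^\perp$ and supported in the dual of this lattice.

Integrate first over $J_0$. Since $h\mapsto h^{-1}u$ is proper on $J_0$, this is a finite sum. By Lemma 5.1, the terms just considered add up to $A_k(\varphi)$ for $x_k$ and to $\varphi(0)$ for $x$, where $\varphi$ is as in Lemma 4.1. If $\beta$ is split there are no other terms, and (ii) and (iii) follow.

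If $\beta$ is inert, there remains a fixed finite linear combination of terms $\mathsf h_\Lambda^\natural(w',\varpi^kv)$ with $w'\in J_0u$. Proposition 5.2, and Lemma 4.1 for $W$, give
$$\mathsf h^\natural_\Lambda(w',\varpi^kv)\approx\mathsf h^\natural_\Lambda(w',0)+\mathbf 1_\Lambda(w')\,\kappa\,(k+\mathrm{val}\,c_i).$$
Since $c_i=P^{[i]}$, this proves (i). ∎

# Part 3. Proof of the main theorem

## 6. The proof of AFL

We start from the following known result.

**Theorem 6.1** ([Z21], [MZ], and in this generality [ZZ, Theorem 1.4, case $t=0$]). *Let $p$ be odd and let $x$ be regular semisimple. Then $\mathrm{Orb}(x,0)=0$ and $\partial\mathrm{Orb}(x)=-\mathrm{Int}(x)\log q$.*

The vanishing at $s=0$ is the easy half of the Jacquet–Rallis fundamental lemma.

*Proof of Theorem 3.5.* We show that $\mathbf O(x,-1)=0$ and $\mathrm{Int}(x)=\partial(x)$, by induction on $\sum m_i$. The case $\sum m_i=0$ is Theorem 6.1.

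By Lemmas 2.1 and 3.4 we may assume that $x$ is strongly semisimple. Choose a block and form $x_k$ as in Part 2. The induction hypothesis gives $\mathbf O(x_k,-1)=0$ and $\mathrm{Int}(x_k)=\partial(x_k)$. In particular $\mathbf O(x,-1)=0$, by Proposition 4.2.

Now compare Propositions 4.2 and 5.5. If the block is split, they give $\mathrm{Int}(x)=\partial(x)$ at once. If it is inert, they give
$$\mathrm{Int}(x)-\partial(x)+(\alpha'-\alpha)(k+\mathrm{val}\,P^{[i]})\approx0 .$$
Subtracting consecutive terms shows that $\alpha'=\alpha$. Hence $\mathrm{Int}(x)=\partial(x)$, which is rational. ∎

## Appendix A. Invariant Chow groups for formal schemes

### A.1. Cycles

Let $\mathbb V=\mathbb U\oplus\bigoplus\mathbb W_i$ be an orthogonal decomposition with blocks $(E_i,\mathbb W_i)$, and let $H=\prod\mathrm U(\mathbb W_i)$. An *$H$-space* is a formal scheme $\mathcal X$ with a continuous $H$-action and an equivariant locally projective morphism to $\mathcal N$, over which lattices in $\mathbb U$ and in $\prod E_i$ lift. Examples are $Y$, the locus $\mathcal N^g$ for semisimple $g$, the models, and the divisors $\mathcal D$ of §5.2.

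The vertex lattice of a point of $\mathcal X$ is at bounded distance from the sum of a fixed lattice in $\mathbb U$ and integral $O_{E_i}$-lattices of bounded discriminant. So these vertex lattices form finitely many $H$-orbits. By §3.1(b), the irreducible components of $\mathcal X_{\rm red}$ are proper, have compact open stabilizers, and form finitely many orbits.

For an affine open $\mathrm{Spf}\,A\subset\mathcal X$, the ring $A$ is excellent, and restriction maps are flat. A *cycle* on $\mathcal X$ is a compatible family of cycles on the schemes $\mathrm{Spec}\,A$. We define families of rational functions, and of rational sections of line bundles, in the same way, allowing rational exponents. The same definitions apply to vector bundles over $\mathcal X$.

Let $\mathrm{Ch}_d^H(\mathcal X)$ be the group of invariant vertical $d$-cycles, modulo the divisors of invariant families of functions on vertical subvarieties of dimension $d+1$. Projective push-forward is defined over each $\mathrm{Spec}\,A$, using Grothendieck's existence theorem.

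For rational functions $f,f'$ on an integral scheme of this kind, the tame symbols along the prime divisors satisfy
$$\sum_\Gamma\mathrm{div}_\Gamma\,\partial_\Gamma\{f,f'\}=0. \tag{A.1}$$
This is the key formula of [St, Chow Homology and Chern Classes]. It is an identity of cycles, and its terms are canonical.

### A.2. Chern classes

A *frame* on an equivariant vector bundle assigns to each geometric point of characteristic $p$ of each $\mathrm{Spec}\,A$ a filtration of the fiber, with a finite spanning set in each graded piece. The assignment must be compatible with restriction, maps of geometric points, and $H$. A bundle is *framed* if it has a frame.

Frames pass to pull-backs, quotients, extensions and tensor products. They pass to duals, by taking the duals of all bases contained in a spanning set. Hence they pass to subbundles.

**Lemma A.1.** *The bundles $\mathcal L$ and $T_{\mathcal N}$ are framed. A framed line bundle has an invariant rational section on every invariant vertical cycle.*

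*Proof.* By §3.1(a) it suffices to frame the Lie algebra of the universal group, which is defined over $\mathrm{Spec}\,A$. At a geometric point it is a quotient of the Dieudonné module modulo $p$. The graded pieces of the canonical filtration of this module are permuted by Frobenius-linear bijections [O]. An iterate of these is an automorphism of each piece, and its fixed vectors form a finite spanning set.

For a framed line, take the tensor product of the non-zero vectors of the spanning set at a geometric generic point. It is Galois invariant, so a $p$-power of it is a rational section of a power of the line bundle. Functoriality makes this section invariant. ∎

We define $c_1$, and intersection with a Cartier divisor whose line bundle is framed, by means of invariant sections. Two such sections differ by an invariant function. By (A.1), these operations commute with each other and respect invariant rational equivalence.

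Projective bundles of framed bundles have framed tautological bundles. The construction of Segre and Chern classes in [F, §§3.1–3.2] uses only these operations and tautological sections. So it applies to $\mathrm{Ch}^H$, together with the splitting principle and the projection and Whitney formulas.

For a vertical cycle in a framed bundle $\mathcal E$, define $0^!$ as in [F, Proposition 3.3]: take the closure in the projective completion, cap with the top Chern class of the universal quotient bundle, and push forward. For a subbundle $N$ and a vertical cycle $\alpha$, the Whitney formula gives $0^!(N|_\alpha)=c_{\rm top}(\mathcal E/N)\cap\alpha$.

### A.3. The degree

**Lemma A.2.** *Let $\Gamma$ be an infinite group of $\bar k$-automorphisms of $\bar k[[t]]$, trivial modulo $t^2$. For each $r$ there is an $M$ with the following property. If $\phi\in\bar k((t))^\times$ and $h\phi/\phi\equiv1\bmod t^M$ for all $h\in\Gamma$, then $p^r\mid\mathrm{ord}\,\phi$.*

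*Proof.* Suppose that $\mathrm{ord}\,\phi=p^sa$ with $s<r$ and $p\nmid a$. An $a$-th root $\psi$ of $\phi$ has order $p^s$ and satisfies $\psi(h(t))\equiv\psi(t)\bmod t^M$. By Weierstrass preparation, $\psi(U)-\psi(t)$ is a unit times a monic polynomial of degree $p^s$ in $U$. So each $h(t)$ is within $|t|^{M/p^s}$ of one of its roots. Fix $p^r$ distinct elements of $\Gamma$. Two of them are then within $|t|^{M/p^r}$ of each other, which is impossible for large $M$. ∎

A normalized irreducible vertical curve is either proper over $\bar k$ or isomorphic to $\mathrm{Spf}\,\bar k[[t]]$.

**Lemma A.3.** *On an $H$-space, no open subgroup of $H$ acts trivially on a curve $C$ of the second kind. Consequently $\deg_H$ is well defined on $\mathrm{Ch}_0^H$.*

*Proof.* Otherwise the elements of such a subgroup lift over $C$, as do multiples of $w_1w_2^*$ for $w_1,w_2\in\mathbb U$. They generate $\mathrm{End}(\mathbb U)\times\prod\mathrm{End}_{E_i}(\mathbb W_i)$. So an étale $F$-algebra of rank $n$ acts up to isogeny on the $p$-divisible group over $\bar k[[t]]$.

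Each field factor $E'$ cuts out an isocrystal of rank $[E':\mathbb Q_p]$, which is therefore isoclinic at both points. The two slopes agree, because the end point of a Newton polygon is constant. So the group is isoclinic. An isoclinic $p$-divisible group over $\bar k[[t]]$ is isogenous to a constant one [OZ, §3]. Hence a lattice of full rank lifts over $C$, and $C$ is a scheme by §3.1(b). This is a contradiction.

By Lemma A.2, an invariant function on such a curve has order zero. On a proper curve every principal divisor has degree zero. This proves the second assertion. ∎

### A.4. Secondary classes

For line bundles identified after inverting $\varpi$, let $[\mathcal L:\mathcal L']$ be the vertical divisor $\mathcal V$ with $\mathcal L=\mathcal L'(\mathcal V)$.

**Lemma A.4.** *Let $\mathcal Q,\mathcal Q'$ be framed bundles of rank $r$, identified after inverting $\varpi$. There is an operator $\tilde c_r(\mathcal Q,\mathcal Q')$ from invariant cycles to $\mathrm{Ch}^H$, equal to $c_r(\mathcal Q)-c_r(\mathcal Q')$ on vertical cycles, with the following properties.*

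(i) *It satisfies the projection formula, and $\tilde c_r(\mathcal Q,\mathcal Q')+\tilde c_r(\mathcal Q',\mathcal Q'')=\tilde c_r(\mathcal Q,\mathcal Q'')$.*

(ii) *It commutes with intersection by an invariant Cartier divisor which has framed line bundle and contains no horizontal component of the cycle.*

(iii) *Let $\mathcal L\subset\mathcal Q$ and $\mathcal L'\subset\mathcal Q'$ be invariant line subbundles which agree after inverting $\varpi$, with quotients $\mathcal T,\mathcal T'$. Then*
$$\tilde c_r(\mathcal Q,\mathcal Q')=c_1(\mathcal L)\,\tilde c_{r-1}(\mathcal T,\mathcal T')+c_{r-1}(\mathcal T')\,[\mathcal L:\mathcal L'].$$

*Proof.* Let $\mathbb P,\mathbb P'$ be the bundles of line quotients, with hyperplane classes $\zeta,\zeta'$. Let $s_j,s_j'$ be the push-forwards of $\zeta^{r-1+j}$ and $\zeta'^{\,r-1+j}$.

For a horizontal cycle $\alpha$, let $\tilde\alpha\subset\mathbb P\times_{\mathcal X}\mathbb P'$ be the closure of the graph over $\alpha[1/\varpi]$. On it we have the vertical divisor $\mathcal V=[\mathcal O(1):\mathcal O'(1)]$. Define $\tilde s_j\cap\alpha$ as the push-forward of
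$$\frac{\zeta^{r-1+j}-\zeta'^{\,r-1+j}}{\zeta-\zeta'}\cap(\mathcal V\cdot\tilde\alpha).$$
On vertical cycles put $\tilde s_j=s_j-s_j'$. Only Chern classes on vertical cycles are used.

Property (i) holds for $\tilde s_j$ because the divisors $\mathcal V$ add. Property (ii) holds because a divisor commutes with $\mathcal V$, and because $\tilde\alpha$ pushes forward to the pull-back of $\alpha$ in both $\mathbb P$ and $\mathbb P'$. For two pairs of bundles, commuting their divisors $\mathcal V$ on the joint graph closure gives
$$(a-a')\,\tilde b=(b-b')\,\tilde a$$
for any of their classes $a,b$ of the above kind.

Hence the triples $\mathbf s_j=(s_j,s_j',\tilde s_j)$ generate a commutative ring under the product
$$(a,a',\tilde a)(b,b',\tilde b)=(ab,\ a'b',\ a\tilde b+b'\tilde a),$$
and (i) and (ii) pass to products. Define $\mathbf c=(\sum(-1)^j\mathbf s_j)^{-1}$, and let $\tilde c_r$ be the third entry of $\mathbf c_r$.

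For (iii), let $\mathcal D,\mathcal D'$ be the pull-backs to $\tilde\alpha$ of the divisors $\mathbb P(\mathcal T)$ and $\mathbb P(\mathcal T')$. They have the same horizontal part, which is the graph closure for $(\mathcal T,\mathcal T')$. Their difference is $\mathcal V-[\mathcal L:\mathcal L']$. Expanding with $N=r-2+j$, the third entry of
$$\mathbf s_j(\mathcal Q)-\mathbf c_1(\mathcal L)\,\mathbf s_{j-1}(\mathcal Q)-\mathbf s_j(\mathcal T)$$
is the push-forward of $\zeta^N\cap\mathcal D^{\rm vert}-\zeta'^{\,N}\cap\mathcal D'^{\,\rm vert}$. This vanishes, since $\mathcal D^{\rm vert}$ has zero image in $\mathbb P$ and $\mathcal D'^{\,\rm vert}$ has zero image in $\mathbb P'$. Thus
$$\mathbf c(\mathcal Q)=(1+\mathbf c_1(\mathcal L))\,\mathbf c(\mathcal T).$$

It remains to see that $\mathbf c_j$ vanishes above the rank. By the last formula this holds on the graph closure in the product of the two flag bundles. That closure is birational to the first flag bundle, and pull-back to a flag bundle is injective. Taking terms of degree $r$ now gives (iii). ∎
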